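\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\begin{document}
\title[Single box testing]{A Good-$\lambda$ Lemma on products of trees, $T1$ theorems with a single box, and Carleson measures for the Dirichlet space of the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be a product weight and $\mu$ an arbitrary positive measure on a product of $N$ trees. Suppose that $2\leq p<\infty$ and $N$ is arbitrary, or that $1<p<\infty$ and $N\leq 3$. We bound the norm of the Hardy operator from $\ell^{p}(\alpha)$ to $L^{p}(\mu)$ by a large multiple of its single box testing constant plus a small multiple of the norm itself. Hence the box, hereditary and capacitary conditions each characterize boundedness. This settles the Carleson embedding problem with $p=2$ on four or more trees, and the problem with $p\neq 2$ on two and three trees. Averaging over translated grids then gives a Kerman-Sawyer trace theorem for product fractional integrals, and a single box characterization of the Carleson measures for the Dirichlet space of the polydisc in every dimension. The main step is to show that a family of boxes with few nested pairs carries little energy.
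\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Embedding theorems for spaces of analytic functions go back to Carleson \cite{Car}, who showed that the Hardy space of the disc embeds in $L^{2}(\mu)$ exactly when the mass of each Carleson box is at most a fixed multiple of its side length. For the Dirichlet space, Stegenga \cite{Ste} gave a characterization by capacities of unions of arcs, in line with the trace theorems of Maz'ya, Adams and Dahlberg for Riesz potentials (see \cite{AdHe}). Kerman and Sawyer \cite{KeSa}, \cite{KeSa2} found that capacities can be replaced by a testing condition over single cubes or boxes. Arcozzi, Rochberg and Sawyer \cite{ArRoSa} reduced the matter to an $L^{p}$ inequality for the Hardy operator on a tree. In one parameter, testing conditions have since reached singular integrals, most recently the Riesz transforms with two arbitrary measures \cite{Rie}.

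With several parameters one does not expect single boxes to suffice. They fail for the Hardy space of the bidisc by an example of Carleson \cite{Car2}, and Chang's theorem \cite{Cha} requires arbitrary open sets. Even the two dimensional Hardy operator of Sawyer \cite{Saw} needs three separate conditions. There is also no maximum principle for multiparameter potentials, and the strong maximal operator of a general measure is unbounded. Nevertheless Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{ArMoPeSa} extended Stegenga's theorem to the bidisc, by proving that the maximum principle fails only on sets of small capacity. This `surrogate maximum principle' led Arcozzi, Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{ArMoPsVoZo} for $N=2$, and the last four of these authors \cite{MoPsVoZo} for $N=3$, to the following result.

\begin{theorem}[\cite{ArMoPsVoZo}, \cite{MoPsVoZo}]
\label{known}Let $N=2$ or $3$, let $R=R_{1}\times \dots \times R_{N}$ range over the dyadic rectangles in $[0,1)^{N}$, and let $\alpha (R)=\prod_{i}\alpha _{i}(R_{i})$ with $\alpha_i\geq 0$. A finite positive measure $\mu$ satisfies
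\begin{equation*}
\sum_{R}\alpha (R)\left( \int_{R}g\,d\mu \right) ^{2}\lesssim \int g^{2}d\mu ,\ \ \ \ \ g\geq 0,
\end{equation*}
if and only if $\sum_{R\subset R_{0}}\alpha (R)\mu (R)^{2}\lesssim \mu (R_{0})$ for every dyadic rectangle $R_{0}$.
\end{theorem}

Two questions were left open: whether this holds for $N\geq 4$, and whether it holds for exponents other than $2$, even when $N=2$. Mozolyako, Psaromiligkos and Volberg devote the note \cite{MoPsVo} to these questions and to the reasons why the existing proofs break down; see also \cite{MoVo}. As far as we know, Theorem \ref{known} has remained the best result for $N\geq 2$.

In this paper we answer the first question for every $N$, and indeed for every $p\geq 2$, and we answer the second for every $1<p<\infty$ when $N\leq 3$. We do not settle the case in which both $N\geq 4$ and $1<p<2$.

Our main inequality resembles the Good-$\lambda$ Lemma of Sawyer, Shen and Uriarte-Tuero \cite{SaShUr}. There the pairs of cubes that testing cannot reach, namely the touching ones, are not estimated outright. Their contribution is bounded by a large multiple of the hypotheses plus a small multiple of the operator norm, which is finite after truncation and is then absorbed. For us the pairs out of reach are the boxes that \emph{cross}, meaning that they intersect without being nested. We show that they can be handled by an estimate of the same form: for $0<\lambda <1$,
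\begin{equation*}
\mathfrak{N}\leq C\left( \frac{1}{\lambda ^{p-1}}\mathfrak{T}+\lambda ^{\kappa }\mathfrak{N}\right) ,
\end{equation*}
where $\mathfrak{N}$ is the norm of the Hardy operator and $\mathfrak{T}$ is its box testing constant. We define these quantities next.

\subsection{Products of trees}

Let $\mathcal{T}_{1},\dots ,\mathcal{T}_{N}$ be finite rooted trees. For vertices of one tree, $a\leq a^{\prime }$ means that $a^{\prime }$ lies on the path from $a$ to the root, endpoints included. We give $\mathcal{T}\equiv \mathcal{T}_{1}\times \dots \times \mathcal{T}_{N}$ the product order and call its elements $R=(R_{1},\dots ,R_{N})$ \emph{boxes}. A \emph{product weight} is a function $\alpha (R)=\prod_{i=1}^{N}\alpha _{i}(R_{i})$ with $\alpha _{i}\geq 0$.

\begin{definition}
A \emph{measure} $\mu$ on $\mathcal{T}$ is a finite set $X$ of points, each having a mass $\mu (x)>0$ and a position in $\mathcal{T}$. Distinct points may have the same position. We write $x\leq R$ if the position of $x$ is at most $R$, and we set
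\begin{equation*}
\int_{R}g\,d\mu \equiv \sum_{x\leq R}g(x)\mu (x),\ \ \ \ \ |R|_{\mu }\equiv \int_{R}d\mu .
\end{equation*}
A function on $\mathcal{T}$ is evaluated at $x$ by evaluating it at the position of $x$.
\end{definition}

\begin{notation}
Throughout, $1<p<\infty$ and $q=\frac{p}{p-1}$. The pair $(p,N)$ is \emph{admissible} if $p\geq 2$ or $N\leq 3$. Constants never depend on the trees, the weight or the measure.
\end{notation}

\subsection{The Hardy operator and the norm inequality}

The Hardy operator is
\begin{equation*}
\mathbf{I}f(R)\equiv \sum_{R^{\prime }\geq R}\alpha (R^{\prime })f(R^{\prime }),
\end{equation*}
and $\mathfrak{N}$ denotes the best constant in
\begin{equation}
\Vert \mathbf{I}f\Vert _{L^{p}(\mu )}\leq \mathfrak{N}\Vert f\Vert _{\ell ^{p}(\alpha )}.  \label{norm}
\end{equation}
It is finite because $\mathcal{T}$ and $X$ are finite. By duality it is also the best constant in the Carleson embedding
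\begin{equation}
\sum_{R\in \mathcal{T}}\alpha (R)\left( \int_{R}g\,d\mu \right) ^{q}\leq \mathfrak{N}^{q}\int g^{q}d\mu ,\ \ \ \ \ g\geq 0.  \label{embed}
\end{equation}

\subsection{Box testing, hereditary and capacitary conditions}

For $E\subset X$ let
\begin{equation*}
\operatorname{Cap}(E)\equiv \inf \left\{ \Vert f\Vert _{\ell ^{p}(\alpha )}^{p}:f\geq 0,\ \mathbf{I}f\geq 1\text{ on }E\right\} .
\end{equation*}
The \emph{box testing}, \emph{hereditary} and \emph{capacitary} constants $\mathfrak{T}$, $\mathfrak{H}$ and $\mathfrak{C}$ are the best constants in
\begin{align}
\sum_{R\leq R_{0}}\alpha (R)|R|_{\mu }^{q}&\leq \mathfrak{T}^{q}|R_{0}|_{\mu }, && R_{0}\in \mathcal{T},  \label{box} \\
\sum_{R\in \mathcal{T}}\alpha (R)\left( \int_{R}\mathbf{1}_{E}\,d\mu \right) ^{q}&\leq \mathfrak{H}^{q}\mu (E), && E\subset X,  \notag \\
\mu (E)&\leq \mathfrak{C}^{p}\operatorname{Cap}(E), && E\subset X.  \notag
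\end{align}
They satisfy
\begin{equation}
\mathfrak{T}\leq \mathfrak{H}\leq q\mathfrak{C}\leq q\mathfrak{N}.  \label{easy}
\end{equation}
The outer inequalities are immediate. The middle one follows by duality, since for $f\geq 0$ of norm one,
\begin{equation*}
\int_{E}\mathbf{I}f\,d\mu \leq \int_{0}^{\infty }\min \left\{ \mu (E),\mathfrak{C}^{p}t^{-p}\right\} dt=q\mathfrak{C}\mu (E)^{\frac{1}{q}}.
\end{equation*}

\subsection{Potentials and energy}

For a measure $\nu$ on $\mathcal{T}$ we define the Wolff potential $W$ and the energy $\mathcal{E}=\mathcal{E}(\nu )$ by
\begin{equation*}
m(R)\equiv \alpha (R)|R|_{\nu }^{q-1},\ \ \ \ \ W(R)\equiv \sum_{R^{\prime }\geq R}m(R^{\prime }),\ \ \ \ \ \mathcal{E}\equiv \sum_{R}\alpha (R)|R|_{\nu }^{q}=\int W\,d\nu .
\end{equation*}
Thus $W=\mathbf{I}f$ with $f(R)=|R|_{\nu }^{q-1}$, and $\Vert f\Vert _{\ell ^{p}(\alpha )}^{p}=\mathcal{E}$. A \emph{flag} is a pair $(x,R)$ consisting of a point of $\nu$ and a box $R\geq x$. The energy of a set $G$ of flags is
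\begin{equation*}
\mathbf{e}(G)\equiv \sum_{(x,R)\in G}\nu (x)m(R),
\end{equation*}
so that the set of all flags has energy $\mathcal{E}$.

\section{The Good-$\protect\lambda$ Lemma}

All of our characterizations are derived from the following inequality, which is proved in Section \ref{sec proof}.

\begin{lemma}[The Good-$\protect\lambda$ Lemma]
Let $(p,N)$ be admissible. There are positive constants $C$ and $\kappa$, depending only on $p$ and $N$, such that for every product weight $\alpha$ and every measure $\mu$ on $\mathcal{T}$,
\begin{equation}
\mathfrak{N}\leq C\left( \frac{1}{\lambda ^{p-1}}\mathfrak{T}+\lambda ^{\kappa }\mathfrak{N}\right) ,\ \ \ \ \ 0<\lambda <1.  \label{good lambda}
\end{equation}
\end{lemma}

\begin{remark}
In \cite{SaShUr} the small factor comes from averaging the mass of a boundary strip over translations of the grid. An abstract tree has no translations, and we average instead with respect to the energy of an extremal measure. Translations return in Theorems \ref{trace} and \ref{polydisc}.
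\end{remark}

\subsection{Corollaries}

The first corollary is our main theorem.

\begin{theorem}
\label{T1}Let $(p,N)$ be admissible. For every product weight $\alpha$ and every measure $\mu$ on a product of $N$ trees,
\begin{equation*}
\mathfrak{N}\approx \mathfrak{C}\approx \mathfrak{H}\approx \mathfrak{T},
\end{equation*}
with constants depending only on $p$ and $N$.
\end{theorem}

\begin{proof}
Choose $\lambda$ so that $C\lambda ^{\kappa }\leq \frac{1}{2}$. Since $\mathfrak{N}$ is finite, (\ref{good lambda}) gives $\mathfrak{N}\leq 2C\lambda ^{1-p}\mathfrak{T}$. Now use (\ref{easy}).
\end{proof}

\begin{remark}
\label{infinite}The implication from (\ref{box}) to (\ref{embed}) extends to infinite trees of sets. Suppose each $\mathcal{T}_{i}$ is a rooted tree of Borel sets, in which the children of a set are finitely many pairwise disjoint subsets of it. Let $\mu$ be a finite Borel measure on the product of the roots. Cut the trees at depth $L$, which does not increase $\mathfrak{T}$. Merge all points having the same smallest box, and replace $g$ by its averages over the merged sets. This leaves the left side of (\ref{embed}) unchanged and does not increase $\int g^{q}d\mu$. Apply Theorem \ref{T1} and let $L\rightarrow \infty$.
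\end{remark}

Next we extend the trace theorem of \cite{KeSa} to several parameters. Write $\mathbb{R}^{n}=\mathbb{R}^{n_{1}}\times \dots \times \mathbb{R}^{n_{N}}$, fix $0<s_{i}<n_{i}$, and set
\begin{equation*}
K(x,y)\equiv \prod_{i=1}^{N}|x_{i}-y_{i}|^{s_{i}-n_{i}},\ \ \ \ \ I^{s}\nu (x)\equiv \int K(x,y)\,d\nu (y).
\end{equation*}
A \emph{rectangle} is a product of half open cubes $R_{i}\subset \mathbb{R}^{n_{i}}$ with sides parallel to the axes.

\begin{theorem}
\label{trace}Let $(p,N)$ be admissible and let $\mu$ be a locally finite positive Borel measure on $\mathbb{R}^{n}$. Then the best constants in
\begin{align*}
\Vert I^{s}(f\,dx)\Vert _{L^{p}(\mu )}&\leq \mathfrak{N}_{s}\Vert f\Vert _{L^{p}(\mathbb{R}^{n})}, && f\geq 0, \\
\int_{R}I^{s}(\mathbf{1}_{R}\mu )^{q}\,dx&\leq \mathfrak{T}_{s}^{q}|R|_{\mu }, && R\text{ a rectangle},
\end{align*}
satisfy $\mathfrak{T}_{s}\leq \mathfrak{N}_{s}\leq C\mathfrak{T}_{s}$, where $C$ depends only on $p$ and the numbers $n_{i},s_{i}$.
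\end{theorem}

\begin{proof}
By duality $\mathfrak{N}_{s}$ is the best constant in $\Vert I^{s}(g\mu )\Vert _{L^{q}(\mathbb{R}^{n})}\leq \mathfrak{N}_{s}\Vert g\Vert _{L^{q}(\mu )}$, so $\mathfrak{T}_{s}\leq \mathfrak{N}_{s}$.

Fix $M\in \mathbb{N}$. For $\gamma \in \lbrack 0,2^{M})^{n}$ let $\mathcal{D}^{\gamma }$ consist of the translates by $\gamma$ of the products of standard dyadic cubes with side lengths at most $2^{M}$. Put
\begin{equation*}
k(R)\equiv \prod_{i=1}^{N}\ell (R_{i})^{s_{i}-n_{i}},\ \ \ \ \ \alpha (R)\equiv k(R)^{q}|R|,\ \ \ \ \ K^{\gamma }(x,y)\equiv \sum_{R\in \mathcal{D}^{\gamma }:\ x,y\in R}k(R),
\end{equation*}
where $|R|$ is Lebesgue measure, and let $I^{\gamma }$ be the operator with kernel $K^{\gamma }$. Summing a geometric series in each factor gives $K^{\gamma }\lesssim K$. Conversely, let $\gamma$ be uniformly distributed. The cubes of side length $\ell \leq 2^{M}$ separate $x_{i}$ from $y_{i}$ with probability at most $n|x_{i}-y_{i}|/\ell$, and the $\gamma _{i}$ are independent. Keeping only the side lengths $\ell \geq 2n|x_{i}-y_{i}|$, we obtain
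\begin{equation}
K(x,y)\lesssim \mathbb{E}_{\gamma }K^{\gamma }(x,y)\ \ \ \ \ \text{whenever }2n\max_{i}|x_{i}-y_{i}|\leq 2^{M}.  \label{average}
\end{equation}

For every positive measure $\nu$ we have
\begin{equation}
\sum_{R\in \mathcal{D}^{\gamma }}\alpha (R)|R|_{\nu }^{q}\leq \int (I^{\gamma }\nu )^{q}dx\lesssim \sum_{R\in \mathcal{D}^{\gamma }}\alpha (R)|R|_{\nu }^{q}.  \label{multi Wolff}
\end{equation}
The first inequality holds because $I^{\gamma }\nu =\sum_{R}k(R)|R|_{\nu }\mathbf{1}_{R}$ and $q>1$. When $N=1$ the second is Wolff's inequality, Lemma \ref{Wolff} in the Appendix. For $N>1$, fix $x^{\prime }=(x_{2},\dots ,x_{N})$ and apply that lemma in the variable $x_{1}$ to the measure
\begin{equation*}
E\mapsto \sum_{R^{\prime }\ni x^{\prime }}k(R^{\prime })\nu (E\times R^{\prime }),
\end{equation*}
where $R^{\prime }$ ranges over the rectangles of the grid in the last $N-1$ factors. Then integrate in $x^{\prime }$ and use induction on $N$ for each of the measures $\nu (R_{1}\times \cdot )$.

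Apply the first inequality in (\ref{multi Wolff}) to $\nu =\mathbf{1}_{R_{0}}\mu$, keeping only the rectangles $R\subset R_{0}$ and integrating only over $R_{0}$. Since $K^{\gamma }\lesssim K$, this gives (\ref{box}) on $\mathcal{D}^{\gamma }$ with $\mathfrak{T}\lesssim \mathfrak{T}_{s}$. The maximal rectangles of $\mathcal{D}^{\gamma }$ are pairwise disjoint, and Remark \ref{infinite} applies in each of them. Together with the second inequality in (\ref{multi Wolff}) this yields
\begin{equation*}
\Vert I^{\gamma }(g\mu )\Vert _{L^{q}(\mathbb{R}^{n})}\lesssim \mathfrak{T}_{s}\Vert g\Vert _{L^{q}(\mu )},
\end{equation*}
uniformly in $\gamma$ and $M$. Average over $\gamma$, use (\ref{average}) and Minkowski's inequality, and let $M\rightarrow \infty$.
\end{proof}

\subsubsection{Carleson measures on the polydisc}

For $\beta =(\beta _{1},\dots ,\beta _{N})$ with $\beta _{i}\geq 0$, let $\mathcal{H}_{\beta }$ be the space of holomorphic functions $F=\sum_{j}c_{j}z^{j}$ on $\mathbb{D}^{N}$ with
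\begin{equation*}
\Vert F\Vert _{\beta }^{2}\equiv \sum_{j}|c_{j}|^{2}\prod_{i=1}^{N}(j_{i}+1)^{1-\beta _{i}}<\infty .
\end{equation*}
The Dirichlet space is $\mathcal{H}_{0}$. For an arc $J\subset \mathbb{R}/\mathbb{Z}$ let $\widehat{J}\equiv \{\rho e^{2\pi i\theta }:\theta \in J,\ 1-|J|\leq \rho <1\}$. For a product of arcs $R=J_{1}\times \dots \times J_{N}$ let $\widehat{R}\equiv \prod_{i}\widehat{J_{i}}$ and $\alpha (R)\equiv \prod_{i}|J_{i}|^{-\beta _{i}}$.

\begin{theorem}
\label{polydisc}Let $N\geq 1$ and $\beta _{1}+\dots +\beta _{N}<1$. A finite positive Borel measure $\mu$ on $\mathbb{D}^{N}$ satisfies $\int |F|^{2}d\mu \leq A\Vert F\Vert _{\beta }^{2}$ for all $F\in \mathcal{H}_{\beta }$ if and only if
\begin{equation*}
\sum_{R\subset R_{0}}\alpha (R)\mu (\widehat{R})^{2}\leq B\mu (\widehat{R_{0}})\ \ \ \ \ \text{for all }R_{0},
\end{equation*}
where $R$ and $R_{0}$ range over products of dyadic arcs. The best constants $A$ and $B$ are comparable, with constants depending only on $N$ and $\beta$.
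\end{theorem}

\begin{proof}
We first pass to real parts, as in \cite{ArRoSa2}, \cite{ArMoPeSa} and the accretive $Tb$ theorem of \cite{SaShUr}. For an equivalent norm, $\mathcal{H}_{\beta }$ has reproducing kernel $K(z,w)=\prod_{i}k_{i}(z_{i}\overline{w_{i}})$, where
\begin{equation*}
k_{i}(\zeta )=(1-\zeta )^{-\beta _{i}}\ \text{ if }\beta _{i}>0,\ \ \ \ \ k_{i}(\zeta )=L+\log \frac{1}{1-\zeta }\ \text{ if }\beta _{i}=0.
\end{equation*}
In the first case $|\arg k_{i}|\leq \frac{\pi }{2}\beta _{i}$, and in the second $\arg k_{i}\rightarrow 0$ uniformly as $L\rightarrow \infty$. So for a large fixed $L$ we have $\operatorname{Re}K\approx |K|$. The embedding is equivalent to boundedness on $L^{2}(\mu )$ of the Hermitian form with kernel $K$. On nonnegative functions this form agrees with that of $\operatorname{Re}K$. Thus $A$ is comparable to the best constant $A^{\prime }$ in
\begin{equation}
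\iint |K(z,w)|g(z)g(w)\,d\mu (z)d\mu (w)\leq A^{\prime }\int g^{2}d\mu ,\ \ \ \ \ g\geq 0.  \label{modulus}
\end{equation}

For $\gamma \in (\mathbb{R}/\mathbb{Z})^{N}$ let $\mathcal{D}^{\gamma }$ be the products of dyadic arcs translated by $\gamma$, and set
\begin{equation*}
K^{\gamma }(z,w)\equiv \sum_{R\in \mathcal{D}^{\gamma }:\ z,w\in \widehat{R}}\alpha (R),\ \ \ \ \ \mathcal{E}^{\gamma }(\nu )\equiv \iint K^{\gamma }d\nu d\nu =\sum_{R\in \mathcal{D}^{\gamma }}\alpha (R)\nu (\widehat{R})^{2}.
\end{equation*}
If $z_{i},w_{i}\in \widehat{J}$, then $|1-z_{i}\overline{w_{i}}|\lesssim |J|$. Conversely, suppose $1\geq 2^{-j}\geq C|1-z_{i}\overline{w_{i}}|$ with $C$ a large absolute constant. Then with probability at least $\frac{1}{2}$, both points lie in $\widehat{J}$ for one translated dyadic arc $J$ of length $2^{-j}$. For $j=0$ any two points do. Summing over $j$ in each factor gives $K^{0}\lesssim |K|\lesssim \mathbb{E}_{\gamma }K^{\gamma }$.

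Each $\widehat{R}$ with $R\in \mathcal{D}^{\gamma }$ is covered by at most $2^{N}$ untranslated boxes with the same side lengths, and each of these is used at most $2^{N}$ times. So $\mathcal{E}^{\gamma }\leq 4^{N}\mathcal{E}^{0}$, and the left side of (\ref{modulus}) is comparable to $\mathcal{E}^{0}(g\mu )$. Theorem \ref{T1} with $p=2$ and Remark \ref{infinite} now give $A^{\prime }\approx B$.
\end{proof}

The restriction on $\beta$ cannot be dropped. For $N=2$ and $\beta =(\frac{1}{2},\frac{1}{2})$, the kernel $K$ restricts to the Szeg\H{o} kernel on the diagonal. Normalized arc length on $\{(z,z):|z|=\rho \}$ therefore has $A\lesssim 1$, whereas the terms with $J_{1}=J_{2}$ give $B\geq \log _{2}\frac{1}{1-\rho }$.

\section{Proof of the Good-$\protect\lambda$ Lemma\label{sec proof}}

We split the energy of an extremal measure into good flags, to which the testing condition applies, and bad flags, whose energy will be absorbed. Since $\mathfrak{N}$ and $\mathfrak{T}$ depend continuously on the numbers $\alpha _{i}(R_{i})$, we assume from now on that all these numbers are positive.

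\subsection{Good and bad flags}

\begin{definition}
Let $\nu$ be a measure on $\mathcal{T}$ and $\lambda >0$. A set $G$ of flags is $\lambda$\emph{-thin} if
\begin{equation*}
\sum_{R^{\prime }\geq R:\ (x,R^{\prime })\in G}m(R^{\prime })\leq \lambda W(x)\ \ \ \ \ \text{for every }(x,R)\in G.
\end{equation*}
\end{definition}

\begin{proposition}
\label{thin}Let $(p,N)$ be admissible. There are $C_{0}\geq 1$ and $\kappa >0$, depending only on $p$ and $N$, such that for every measure $\nu$, every $\lambda >0$ and every $\lambda$-thin set $G$,
\begin{equation*}
\mathbf{e}(G)\leq C_{0}\lambda ^{\kappa }\mathcal{E}(\nu ).
\end{equation*}
\end{proposition}

We prove this in Subsection \ref{sub thin}. Assuming it, we now derive (\ref{good lambda}).

We may suppose $\mathfrak{N}>0$. By compactness there is $g\geq 0$ with $\int g^{q}d\mu =1$ for which equality holds in (\ref{embed}). Let $\nu =g\mu$, with the points where $g=0$ discarded, so that $\mathcal{E}=\mathfrak{N}^{q}$. Define
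\begin{align*}
G_{1}&\equiv \left\{ (x,R):W(x)<\tfrac{1}{2}\mathfrak{N}^{q}g(x)^{q-1}\right\} , \\
G_{2}&\equiv \left\{ (x,R):W(R)\leq \lambda W(x)\right\} , \\
G_{3}&\equiv \Big\{ (x,R)\notin G_{2}:\sum_{R^{\prime }\geq R:\ (x,R^{\prime })\notin G_{2}}m(R^{\prime })\leq \lambda W(x)\Big\} .
\end{align*}
Call a flag \emph{bad} if it lies in one of these sets, and \emph{good} otherwise. We have $\mathbf{e}(G_{1})\leq \frac{1}{2}\mathfrak{N}^{q}\int g^{q}d\mu =\frac{1}{2}\mathcal{E}$. Both $G_{2}$ and $G_{3}$ are $\lambda$-thin by their definitions. Hence
\begin{equation}
\mathbf{e}(\text{bad})\leq \left( \tfrac{1}{2}+2C_{0}\lambda ^{\kappa }\right) \mathcal{E}.  \label{bad}
\end{equation}

To treat the good flags, let
\begin{equation*}
U(R)\equiv \sum_{R^{\prime }\geq R}m(R^{\prime })W(R^{\prime })^{p-1}\leq W(R)^{p}.
\end{equation*}
Applying (\ref{box}) to each box $R^{\prime }$, and then (\ref{norm}) to $W$, gives
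\begin{align}
\sum_{R}\alpha (R)|R|_{\mu }^{q}U(R)&=\sum_{R^{\prime }}m(R^{\prime })W(R^{\prime })^{p-1}\sum_{R\leq R^{\prime }}\alpha (R)|R|_{\mu }^{q}  \label{use box} \\
&\leq \mathfrak{T}^{q}\int U\,d\mu \leq \mathfrak{T}^{q}\int W^{p}d\mu \leq \mathfrak{T}^{q}\mathfrak{N}^{p}\mathcal{E}.  \notag
\end{align}
Let $(x,R)$ be good. The boxes $R^{\prime }\geq R$ with $W(R^{\prime })>\lambda W(x)$ then have total $m$-mass greater than $\lambda W(x)$. Therefore
\begin{equation*}
U(R)\geq \lambda ^{p}W(x)^{p}\geq \left( \frac{\lambda }{2}\right) ^{p}\mathfrak{N}^{pq}g(x)^{q},
\end{equation*}
that is, $g(x)\leq (2/\lambda )^{p-1}\mathfrak{N}^{-p}U(R)^{1/q}$. By H\"{o}lder's inequality and (\ref{use box}),
\begin{align*}
\mathbf{e}(\text{good})&\leq \left( \frac{2}{\lambda }\right) ^{p-1}\mathfrak{N}^{-p}\sum_{R}\alpha (R)|R|_{\nu }^{q-1}|R|_{\mu }U(R)^{\frac{1}{q}} \\
&\leq \left( \frac{2}{\lambda }\right) ^{p-1}\mathfrak{N}^{-p}\mathcal{E}^{\frac{1}{p}}\left( \mathfrak{T}^{q}\mathfrak{N}^{p}\mathcal{E}\right) ^{\frac{1}{q}}=\left( \frac{2}{\lambda }\right) ^{p-1}\frac{\mathfrak{T}}{\mathfrak{N}}\mathcal{E}.
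\end{align*}
Since $\mathcal{E}=\mathbf{e}(\text{good})+\mathbf{e}(\text{bad})$, this and (\ref{bad}) give $\mathfrak{N}\leq 2^{p}\lambda ^{1-p}\mathfrak{T}+4C_{0}\lambda ^{\kappa }\mathfrak{N}$, which is (\ref{good lambda}).

\subsection{Control of thin sets\label{sub thin}}

We prove Proposition \ref{thin} by induction on $N$. When $N=1$, the boxes $R$ with $(x,R)\in G$ form a chain for each fixed $x$. Thinness at the smallest of them bounds their total $m$-mass by $\lambda W(x)$, and so $\mathbf{e}(G)\leq \lambda \mathcal{E}$.

Now let $N\geq 2$. Admissibility persists when $N$ decreases, so we may assume the proposition for all smaller numbers of factors, with common constants $C_{1}\geq 1$ and $0<\kappa _{1}\leq 1$.

\begin{notation}
For the rest of this section $\nu \neq 0$ is fixed and $|R|$ means $|R|_{\nu }$. Boxes of measure zero are omitted from all sums.
\end{notation}

On the triples $(x,R,R^{\prime })$ with $x\leq R$ and $x\leq R^{\prime }$ we place the probability measure
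\begin{equation}
\mathbb{P}(x,R,R^{\prime })\equiv \frac{\nu (x)m(R)m(R^{\prime })}{\mathcal{E}\,W(x)}.  \label{prob}
\end{equation}
It is symmetric in $R$ and $R^{\prime }$, and has the following two properties.

\begin{enumerate}
\item[(P1)] The flag $(x,R)$ has law $\mathbf{e}/\mathcal{E}$. So $R$ has law $\alpha (R)|R|^{q}/\mathcal{E}$, and given $R$, the point $x\leq R$ has law $\nu (x)/|R|$.

\item[(P2)] Given $x$, the boxes $R$ and $R^{\prime }$ are independent, each with law $m/W(x)$ on the boxes above $x$.
\end{enumerate}

If both flags lie in a thin set, then $R$ and $R^{\prime }$ usually cross. We will see that crossing forces two groups of coordinates of $R$ to be roughly independent given $x$. The induction hypothesis, applied to each group in turn, then produces many nested pairs.

\subsubsection{Slices}

Fix a nonempty proper subset $S$ of $\{1,\dots ,N\}$. Write $\mathcal{T}=\mathcal{A}\times \mathcal{B}$, where $\mathcal{A}=\prod_{i\in S}\mathcal{T}_{i}$ and $\mathcal{B}=\prod_{i\notin S}\mathcal{T}_{i}$. The letters $a,a^{\prime }$ denote elements of $\mathcal{A}$, and $b,b^{\prime }$ elements of $\mathcal{B}$. A box is written $a\times b$, its weight is $\alpha (a)\alpha (b)$, and the position of $x$ is $a_{x}\times b_{x}$.

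Let $\nu _{a}$ be the measure on $\mathcal{B}$ formed by the points $x$ with $a_{x}\leq a$, placed at $b_{x}$. Let $\nu ^{b}$ be the measure on $\mathcal{A}$ formed by the points with $b_{x}\leq b$, placed at $a_{x}$. The potentials of these \emph{slices} at $x$ are respectively
\begin{equation*}
u(x,a)\equiv \sum_{b\geq b_{x}}\alpha (b)|a\times b|^{q-1},\ \ \ \ \ v(x,b)\equiv \sum_{a\geq a_{x}}\alpha (a)|a\times b|^{q-1}.
\end{equation*}
The energy of a set $G$ of flags is the sum over $a$ of $\alpha (a)$ times the $\nu _{a}$-energy of its slice $\{(x,b):(x,a\times b)\in G\}$, and likewise for the slices $\nu ^{b}$. In particular,
\begin{equation}
\mathcal{E}=\sum_{a}\alpha (a)\mathcal{E}(\nu _{a})=\sum_{b}\alpha (b)\mathcal{E}(\nu ^{b}).  \label{slices}
\end{equation}
Given $x$, the two components of the random box $R$ have the laws
\begin{equation}
\frac{\alpha (a)u(x,a)}{W(x)}\ \ \ \text{ and }\ \ \ \frac{\alpha (b)v(x,b)}{W(x)}.  \label{marginals}
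\end{equation}
The density of their joint law with respect to the product of these laws is
\begin{equation*}
D_{S}(x,a\times b)\equiv \frac{|a\times b|^{q-1}W(x)}{u(x,a)v(x,b)}.
\end{equation*}
Note that $D_{S}=D_{S^{c}}$.

\subsubsection{Crossing pairs}

Let $\mathcal{C}_{S}$ be the event that $R_{i}\leq R_{i}^{\prime }$ for all $i\in S$ and $R_{i}^{\prime }\leq R_{i}$ for all $i\notin S$. The next lemma is modelled on the submodularity of Shannon entropy, with $\log D_{S}$ playing the part of mutual information.

\begin{lemma}
\label{crossing}Let $(p,N)$ be admissible and put $r\equiv \max \{1,q-1\}$. Then for $t\geq 1$,
\begin{equation*}
\mathbb{P}\left( \mathcal{C}_{S}\cap \left\{ D_{S}(x,R)D_{S}(x,R^{\prime })>t^{2r+3}\right\} \right) \leq \frac{6+r^{r}}{t}.
\end{equation*}
\end{lemma}

\begin{proof}
If $r>1$ then $p<2$, so $N\leq 3$ and one of $S$, $S^{c}$ has a single element. Interchanging $R$ and $R^{\prime }$ interchanges $\mathcal{C}_{S}$ and $\mathcal{C}_{S^{c}}$. We may thus assume that \emph{either $r=1$ or $\mathcal{A}$ is a single tree}. Write
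\begin{equation*}
R=a\times b^{\prime },\ \ \ R^{\prime }=a^{\prime }\times b,\ \ \ P\equiv a\times b,\ \ \ Q\equiv a^{\prime }\times b^{\prime },\ \ \ \Lambda \equiv \frac{|R||R^{\prime }|}{|P||Q|}.
\end{equation*}
The event $\mathcal{C}_{S}$ says that $a\leq a^{\prime }$ and $b\leq b^{\prime }$. On it, the points lying below both $R$ and $R^{\prime }$ are exactly those below $P$. By the definition of $D_{S}$,
\begin{equation}
D_{S}(x,R)D_{S}(x,R^{\prime })=D_{S}(x,P)D_{S}(x,Q)\Lambda ^{q-1}.  \label{swap}
\end{equation}
We will factor the right side into nonnegative powers of seven random variables, each having bounded expectation.

\medskip

\textbf{Step 1}. Let $\xi _{1}\equiv D_{S}(x,P)$ and $\xi _{2}\equiv D_{S}(x,Q)$. By (P2), given $x$, the components of $P$ are independent with the laws (\ref{marginals}). The same holds for $Q$. Hence $\mathbb{E}\xi _{1}=\mathbb{E}\xi _{2}=1$.

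\medskip

\textbf{Step 2}. Define the harmonic means
\begin{equation*}
\frac{|R^{\prime }|}{\overline{u}(R^{\prime })}\equiv \int_{R^{\prime }}\frac{d\nu (y)}{u(y,a^{\prime })},\ \ \ \ \ \frac{|R|}{\overline{v}(R)}\equiv \int_{R}\frac{d\nu (y)}{v(y,b^{\prime })},\ \ \ \ \ \frac{|R^{\prime }|}{\overline{W}(R^{\prime })}\equiv \int_{R^{\prime }}\frac{d\nu (y)}{W(y)}.
\end{equation*}
By (P1) and symmetry, each of
\begin{equation*}
\xi _{3}\equiv \frac{\overline{u}(R^{\prime })}{u(x,a^{\prime })},\ \ \ \ \ \xi _{4}\equiv \frac{\overline{v}(R)}{v(x,b^{\prime })},\ \ \ \ \ \xi _{5}\equiv \frac{\overline{W}(R^{\prime })}{W(x)}
\end{equation*}
has expectation $1$.

\medskip

\textbf{Step 3}. For $R^{\prime }=a^{\prime }\times b$ and $b^{\prime }\geq b$ put
\begin{equation*}
c(R^{\prime })\equiv \frac{\alpha (R^{\prime })|R^{\prime }|^{q}}{\overline{W}(R^{\prime })}=m(R^{\prime })\int_{R^{\prime }}\frac{d\nu }{W},\ \ \ \ \ \varphi (R^{\prime },b^{\prime })\equiv \left( \frac{|a^{\prime }\times b^{\prime }|^{q-1}\overline{W}(R^{\prime })}{\overline{u}(R^{\prime })}\right) ^{\frac{1}{r}},
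\end{equation*}
and define
\begin{equation*}
H(a\times b^{\prime })\equiv \sum_{a^{\prime }\geq a}\ \sum_{b\leq b^{\prime }}\frac{c(a^{\prime }\times b)\,\varphi (a^{\prime }\times b,b^{\prime })}{|a^{\prime }\times b^{\prime }|},\ \ \ \ \ \xi _{6}\equiv \frac{H(R)^{r}}{\overline{v}(R)}.
\end{equation*}
We claim that $\mathbb{E}\xi _{6}\leq r^{r}$.

Fix $b^{\prime }$, and let $\sum^{\ast }$ denote summation over all $R^{\prime }=a^{\prime }\times b$ with $b\leq b^{\prime }$. We first show that
\begin{equation}
\int H(a_{y}\times b^{\prime })^{r}d\nu ^{b^{\prime }}(y)\leq r^{r}{\sum }^{\ast }c(R^{\prime })\varphi (R^{\prime },b^{\prime })^{r}.  \label{Doob}
\end{equation}
For $r=1$ this is an identity, obtained by interchanging sum and integral. For $r>1$ let $r^{\prime }=\frac{r}{r-1}$, and take $\psi \geq 0$ of norm one in $L^{r^{\prime }}(\nu ^{b^{\prime }})$. Let $\psi _{a^{\prime }}$ be the $\nu$-average of $\psi$ over $a^{\prime }\times b^{\prime }$, and let $\psi ^{\ast }(y)\equiv \max_{a^{\prime }\geq a_{y}}\psi _{a^{\prime }}$. Since $\mathcal{A}$ is a single tree, Doob's inequality gives $\Vert \psi ^{\ast }\Vert _{L^{r^{\prime }}(\nu ^{b^{\prime }})}\leq r$. Therefore
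\begin{equation*}
{\sum }^{\ast }c(R^{\prime })\psi _{a^{\prime }}^{r^{\prime }}\leq \int \psi ^{\ast }(y)^{r^{\prime }}\sum_{R^{\prime }\geq y}\frac{m(R^{\prime })}{W(y)}\,d\nu ^{b^{\prime }}(y)\leq r^{r^{\prime }}.
\end{equation*}
H\"{o}lder's inequality now yields
\begin{equation*}
\int H(a_{y}\times b^{\prime })\psi (y)\,d\nu ^{b^{\prime }}(y)={\sum }^{\ast }c(R^{\prime })\varphi (R^{\prime },b^{\prime })\psi _{a^{\prime }}\leq r\left( {\sum }^{\ast }c(R^{\prime })\varphi (R^{\prime },b^{\prime })^{r}\right) ^{\frac{1}{r}},
\end{equation*}
and (\ref{Doob}) follows by duality.

Next, by the definitions of $\overline{u}$ and $u$,
\begin{equation*}
\sum_{b\leq b^{\prime }}\frac{\alpha (b)|a^{\prime }\times b|^{q}}{\overline{u}(a^{\prime }\times b)}=\int_{a^{\prime }\times b^{\prime }}\ \sum_{b_{y}\leq b\leq b^{\prime }}\frac{\alpha (b)|a^{\prime }\times b|^{q-1}}{u(y,a^{\prime })}\,d\nu (y)\leq |a^{\prime }\times b^{\prime }|.
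\end{equation*}
The factor $\overline{W}$ cancels in the product $c\varphi ^{r}$, and so
\begin{equation}
{\sum }^{\ast }c(R^{\prime })\varphi (R^{\prime },b^{\prime })^{r}=\sum_{a^{\prime }}\alpha (a^{\prime })|a^{\prime }\times b^{\prime }|^{q-1}\sum_{b\leq b^{\prime }}\frac{\alpha (b)|a^{\prime }\times b|^{q}}{\overline{u}(a^{\prime }\times b)}\leq \mathcal{E}(\nu ^{b^{\prime }}).  \label{pack}
\end{equation}
Finally, $H(a\times b^{\prime })\leq H(a_{y}\times b^{\prime })$ whenever $a_{y}\leq a$. Using (P1) and the definitions of $\overline{v}$ and $v$, we get
\begin{align*}
\mathcal{E}\,\mathbb{E}\xi _{6}&=\sum_{b^{\prime }}\alpha (b^{\prime })\sum_{a}\alpha (a)|a\times b^{\prime }|^{q-1}H(a\times b^{\prime })^{r}\int_{a\times b^{\prime }}\frac{d\nu (y)}{v(y,b^{\prime })} \\
&\leq \sum_{b^{\prime }}\alpha (b^{\prime })\int H(a_{y}\times b^{\prime })^{r}d\nu ^{b^{\prime }}(y).
\end{align*}
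By (\ref{Doob}), (\ref{pack}) and (\ref{slices}), this is at most $r^{r}\mathcal{E}$, as claimed.

\medskip

\textbf{Step 4}. Let $\xi _{7}\equiv 0$ off $\mathcal{C}_{S}$, and on $\mathcal{C}_{S}$ let
\begin{equation*}
\xi _{7}\equiv \Lambda \,\frac{W(x)}{\overline{W}(R^{\prime })}\,\frac{\varphi (R^{\prime },b^{\prime })}{H(R)}.
\end{equation*}
The factor $W(x)$ cancels the one in (\ref{prob}). Summation over $x\leq P$ then cancels the factor $|P|$ in $\Lambda$. What remains is
\begin{equation*}
\mathbb{E}\xi _{7}\leq \sum_{R=a\times b^{\prime }}\frac{\alpha (R)|R|^{q}}{\mathcal{E}\,H(R)}\sum_{a^{\prime }\geq a}\ \sum_{b\leq b^{\prime }}\frac{c(a^{\prime }\times b)\,\varphi (a^{\prime }\times b,b^{\prime })}{|a^{\prime }\times b^{\prime }|}=1.
\end{equation*}

\medskip

\textbf{Step 5}. On $\mathcal{C}_{S}$ we have
\begin{equation*}
\xi _{6}\xi _{7}^{r}=\Lambda ^{r}\left( \frac{W(x)}{\overline{W}(R^{\prime })}\right) ^{r-1}\frac{|Q|^{q-1}W(x)}{\overline{u}(R^{\prime })\overline{v}(R)},\ \ \ \text{ hence }\ \ \ \xi _{3}\xi _{4}\xi _{5}^{r-1}\xi _{6}\xi _{7}^{r}=\Lambda ^{r}D_{S}(x,Q).
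\end{equation*}
Put $\theta \equiv \frac{q-1}{r}\in (0,1]$. Then (\ref{swap}) becomes
\begin{equation*}
D_{S}(x,R)D_{S}(x,R^{\prime })=\xi _{1}\xi _{2}^{1-\theta }\left( \xi _{3}\xi _{4}\xi _{5}^{r-1}\xi _{6}\xi _{7}^{r}\right) ^{\theta }.
\end{equation*}
If every $\xi _{j}$ is at most $t$, the right side is at most $t^{2+(2r+1)\theta }\leq t^{2r+3}$. By Markov's inequality, some $\xi _{j}$ exceeds $t$ with probability at most $(6+r^{r})/t$.
\end{proof}

\subsubsection{Elimination of flags with bounded density}

Here we use the induction hypothesis.

\begin{lemma}
\label{bounded}If $G$ is $\lambda$-thin and $L>0$, then
\begin{equation*}
\mathbf{e}\left( G\cap \{D_{S}\leq L\}\right) \leq 2C_{1}(L\lambda )^{\frac{\kappa _{1}}{2}}\mathcal{E}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\eta \equiv \sqrt{L\lambda }$ and $F_{0}\equiv G\cap \{D_{S}\leq L\}$. Define
\begin{align*}
F_{1}&\equiv \Big\{ (x,a\times b)\in F_{0}:\sum_{b^{\prime }\geq b:\ (x,a\times b^{\prime })\in F_{0}}\alpha (b^{\prime })|a\times b^{\prime }|^{q-1}>\eta u(x,a)\Big\} , \\
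F_{2}&\equiv \Big\{ (x,a\times b)\in F_{1}:\sum_{a^{\prime }\geq a:\ (x,a^{\prime }\times b)\in F_{1}}\alpha (a^{\prime })|a^{\prime }\times b|^{q-1}>\eta v(x,b)\Big\} .
\end{align*}
For each $a$, the slice of $F_{0}\setminus F_{1}$ at $a$ is $\eta$-thin for $\nu _{a}$. For each $b$, the slice of $F_{1}\setminus F_{2}$ at $b$ is $\eta$-thin for $\nu ^{b}$. The induction hypothesis and (\ref{slices}) give $\mathbf{e}(F_{0}\setminus F_{2})\leq 2C_{1}\eta ^{\kappa _{1}}\mathcal{E}$.

It remains to show that $F_{2}$ is empty. Suppose $(x,a\times b)\in F_{2}$, and let $Z$ be the set of $a^{\prime }\geq a$ with $(x,a^{\prime }\times b)\in F_{1}$. We use in turn the definition of $F_{1}$, the bound $D_{S}(x,a^{\prime }\times b)\leq L$, and the definition of $F_{2}$:
\begin{align*}
\sum_{R^{\prime }\geq a\times b:\ (x,R^{\prime })\in G}m(R^{\prime })&\geq \eta \sum_{a^{\prime }\in Z}\alpha (a^{\prime })u(x,a^{\prime }) \\
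&\geq \frac{\eta W(x)}{Lv(x,b)}\sum_{a^{\prime }\in Z}\alpha (a^{\prime })|a^{\prime }\times b|^{q-1}>\frac{\eta ^{2}}{L}W(x)=\lambda W(x).
\end{align*}
This contradicts the thinness of $G$.
\end{proof}

\subsubsection{Completion of the induction}

Let $G$ be $\lambda$-thin. We may assume $\lambda <1$, since otherwise Proposition \ref{thin} is trivial. Let $\mathcal{G}$ be the event that both $(x,R)$ and $(x,R^{\prime })$ belong to $G$. By (P1), (P2) and the Cauchy-Schwarz inequality,
\begin{equation*}
\left( \frac{\mathbf{e}(G)}{\mathcal{E}}\right) ^{2}\leq \mathbb{P}(\mathcal{G}).
\end{equation*}
For each $i$ the vertices $R_{i}$ and $R_{i}^{\prime }$ have a common descendant, so they are comparable. Thus either $R$ and $R^{\prime }$ are nested, or $\mathcal{C}_{S}$ occurs for some nonempty proper subset $S$. By thinness and (P2), the part of $\mathcal{G}$ on which $R$ and $R^{\prime }$ are nested has probability at most $2\lambda$.

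Put $L=\lambda ^{-1/2}$. On $\mathcal{G}\cap \mathcal{C}_{S}$, either $D_{S}(x,R)D_{S}(x,R^{\prime })>\lambda ^{-1}$, or one of the two flags lies in $G\cap \{D_{S}\leq L\}$. Lemma \ref{crossing} with $t=\lambda ^{-1/(2r+3)}$ and Lemma \ref{bounded} give
\begin{equation*}
\mathbb{P}(\mathcal{G})\leq 2\lambda +2^{N}\left( (6+r^{r})\lambda ^{\frac{1}{2r+3}}+4C_{1}\lambda ^{\frac{\kappa _{1}}{4}}\right) .
\end{equation*}
This proves Proposition \ref{thin} with $\kappa =\frac{1}{2}\min \left\{ \frac{1}{2r+3},\frac{\kappa _{1}}{4}\right\}$, and with it the Good-$\lambda$ Lemma.

\begin{remark}
Admissibility was needed only for (\ref{Doob}). When $N\geq 4$ and $p<2$, we have $r>1$ while $\mathcal{A}$ and $\mathcal{B}$ may both have several factors, and Doob's inequality is then unavailable. We do not know whether Theorem \ref{T1} holds in that range.
\end{remark}

\section{Appendix}

For completeness we prove the dyadic form of Wolff's inequality \cite{HeWo} that was used for Theorem \ref{trace}. The argument is the standard stopping time argument of Garsia \cite{Gar}.

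\begin{lemma}
\label{Wolff}Let $0<s<d$ and let $\rho$ be a positive Borel measure on $\mathbb{R}^{d}$. Let $Q$ range over the cubes of side length at most $2^{M}$ in a dyadic grid, and put $h_{Q}\equiv \ell (Q)^{s-d}\rho (Q)$. Then, with $|Q|$ denoting Lebesgue measure,
\begin{equation*}
\int \Big( \sum_{Q}h_{Q}\mathbf{1}_{Q}\Big) ^{q}dx\leq \left( \frac{q}{1-2^{-s}}\right) ^{q}\sum_{Q}h_{Q}^{q}|Q|.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume the right side is finite. By monotone convergence it suffices to treat finitely many generations of subcubes of one maximal cube. Put $F\equiv \sum_{Q}h_{Q}\mathbf{1}_{Q}$, $F^{\ast }\equiv \max_{Q}h_{Q}\mathbf{1}_{Q}$ and $C_{s}\equiv (1-2^{-s})^{-1}$. Summing generation by generation gives $\sum_{Q^{\prime }\subset Q}h_{Q^{\prime }}|Q^{\prime }|\leq C_{s}h_{Q}|Q|$.

For $t>0$, the set $\{F>t\}$ is the union of the maximal cubes $Q_{j}$ with $\sum_{Q\supset Q_{j}}h_{Q}>t$. On $Q_{j}$ we have $F-t\leq \sum_{Q^{\prime }\subset Q_{j}}h_{Q^{\prime }}\mathbf{1}_{Q^{\prime }}$. Hence
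\begin{equation*}
\int (F-t)_{+}\,dx\leq C_{s}\int_{\{F>t\}}F^{\ast }dx.
\end{equation*}
Multiplying by $t^{q-2}$ and integrating in $t$ gives $\int F^{q}\leq qC_{s}\int F^{\ast }F^{q-1}$, so that $\Vert F\Vert _{q}\leq qC_{s}\Vert F^{\ast }\Vert _{q}$. Finally, $(F^{\ast })^{q}\leq \sum_{Q}h_{Q}^{q}\mathbf{1}_{Q}$.
\end{proof}

We close with a consequence of Proposition \ref{thin}. It extends to all admissible $(p,N)$ the partial energy estimate that, for $p=2$ and $N\leq 3$, follows from the surrogate maximum principle of \cite{ArMoPsVoZo} and \cite{MoPsVoZo}.

\begin{theorem}
Let $(p,N)$ be admissible, let $\alpha$ be a positive product weight, and put $\tau \equiv \frac{\kappa }{1+\kappa }$. Then for every measure $\nu$ on $\mathcal{T}$, with total mass $\Vert \nu \Vert$, and every $\delta >0$,
\begin{equation*}
\sum_{R:\ W(R)\leq \delta }\alpha (R)|R|_{\nu }^{q}\leq (1+C_{0})\left( \delta \Vert \nu \Vert \right) ^{\tau }\mathcal{E}(\nu )^{1-\tau }.
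\end{equation*}
\end{theorem}

\begin{proof}
The left side is the energy of the flags with $W(R)\leq \delta$. Those with $W(x)\leq \delta /\lambda$ have energy at most $\delta \Vert \nu \Vert /\lambda$. The others satisfy $W(R)\leq \lambda W(x)$, so they form a $\lambda$-thin set and have energy at most $C_{0}\lambda ^{\kappa }\mathcal{E}(\nu )$. Take $\lambda ^{1+\kappa }=\delta \Vert \nu \Vert /\mathcal{E}(\nu )$.
\end{proof}

\end{document}
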